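\documentclass[12pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rrank}{\mathop{\mbox{\upshape$\R$-rank}}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\cell}{\mathcal{B}}
\newcommand{\Sob}{\mathcal{S}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
\newtheorem{assump}[equation]{Assumption}

\begin{document}

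\title[Convex generation of lattices]{Convex generation and lattices \\ that are not diffuse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an irreducible lattice $\Gamma$, cocompact or not, in a semisimple Lie group that has finite center and real rank at least two. We prove that all of $\Gamma$ can be obtained from a finite subset by repeatedly adjoining the middle term of a progression $gh^{-1}, g, gh$. It follows that $\Gamma$ is not diffuse in the sense of B.~Bowditch, so it has no locally invariant order. This strengthens the theorem of B.~Deroin and S.~Hurtado that $\Gamma$ cannot act on the line, and gives a short new proof of it.

The main step is to show that every coarsely convex length function on $\Gamma$ is sublinear. The reason is that, along singular geodesics, a spectral gap keeps any length function within a bounded distance of its mean, with high probability.
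\end{abstract}

\maketitle

\section{Introduction}\label{Intro}

No finite-index subgroup of $\SL(3,\Z)$ acts nontrivially on the line by orientation-preserving homeomorphisms \cite{Witte}, and the same was conjectured for every irreducible lattice of higher real rank (see \cite{Ghys}). L.~Lifschitz and D.~W.~Morris \cite{LM} proved many noncocompact cases by using bounded generation. That tool is not available for cocompact lattices \cite{CRRZ}, and the conjecture was eventually settled by B.~Deroin and S.~Hurtado \cite{DH}, through a study of the dynamics of a hypothetical action.

We show that a different finiteness property holds for all of these lattices, and that it leads to a stronger conclusion.

\begin{defn}
A subset $C$ of a group is \emph{convex} if
$$ gh^{-1}\in C \text{ and } gh \in C \quad\Longrightarrow\quad g\in C .$$
The smallest convex set containing $F$ is denoted by $\hull(F)$.
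\end{defn}

\begin{thm}\label{Main}
Suppose
\begin{itemize}
\item $G$ is a connected semisimple Lie group whose center is finite,
\item $\Rrank G\ge2$, and
\item $\Gamma$ is an irreducible lattice in $G$.
\end{itemize}
Then $\Gamma=\hull(F)$ for some finite subset $F$ of $\Gamma$.
\end{thm}

\begin{defn}[\cite{Bowditch, Chiswell, LinnellMorris}] \
\begin{enumerate}
\item A point $a$ of a subset $A$ of a group is \emph{extreme} if there is no $h\ne1$ such that $ah^{-1}$ and $ah$ both belong to $A$.
\item A group is \emph{diffuse} if each nonempty finite subset has an extreme point.
\item A partial order on a group is \emph{locally invariant} if, whenever $h \neq 1$, we have $g\prec gh$ or $g\prec gh^{-1}$.
\end{enumerate}
\end{defn}

\begin{cor}\label{NotDiffuse}
Let $\Gamma$ be as in Theorem~\ref{Main}. Then no nontrivial quotient of $\Gamma$ is diffuse or has a locally invariant order. In particular, this applies to $\Gamma$ itself.
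\end{cor}

\begin{eg}
Every finite-index subgroup of $\SL(3,\Z)$, of $\SL\bigl(2,\Z[\sqrt2]\bigr)$, or of a cocompact lattice in $\SL(3,\R)$ contains a nonempty finite set in which each element is the middle term of a nonconstant three-term progression.
\end{eg}

\begin{cor}[Deroin--Hurtado \cite{DH}]\label{NoLine}
If $\Gamma$ is as in Theorem~\ref{Main}, then every orientation-preserving action of $\Gamma$ on $\R$ is trivial.
\end{cor}

\begin{rem} \
\begin{enumerate}
\item Right-orderable groups are diffuse, but the converse fails (see N.~Dunfield's appendix to \cite{KR}). So Corollary~\ref{NotDiffuse} does not follow formally from \cite{DH}, and our proof does not use that paper. To our knowledge, no lattice of higher rank was previously known to have no diffuse subgroup of finite index.
\item The hypothesis on the rank is necessary. A cocompact lattice in a simple linear group of rank one has a diffuse subgroup of finite index \cite{Bowditch, KR}.
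\item Diffuse groups have the unique product property, so they satisfy Kaplansky's unit conjecture \cite{Bowditch}. Corollary~\ref{NotDiffuse} shows that this criterion never applies to an irreducible lattice of higher rank. We do not know whether such a lattice can have unique products.
\end{enumerate}
\end{rem}

Theorem~\ref{Main} will be reduced to a statement about growth.

\begin{defn}
A \emph{length function} on $\Gamma$ is a map $\ell\colon\Gamma\to[0,\infty)$ with $\ell(1)=0$, $\ell(g^{-1})=\ell(g)$, and $\ell(gh)\le\ell(g)+\ell(h)$. It is
\begin{itemize}
\item \emph{coarsely convex} if there is a constant $D \ge 0$, such that
$$\ell(g)\le\max\{\ell(gh^{-1}),\ell(gh)\}+D \quad\text{for all $g,h\in\Gamma$,}$$
\item \emph{sublinear} if $\ell(g)/\|g\|\to0$ as $\|g\|\to\infty$, where $\|g\|$ is the word length with respect to a finite generating set.
\end{itemize}
\end{defn}

\begin{lem}[see \S\ref{ConvexSect}]\label{SublinearToHull}
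If $\Gamma$ is finitely generated, and each coarsely convex length function on $\Gamma$ is sublinear, then $\Gamma$ is the hull of a finite set.
\end{lem}

Lattices are finitely generated, so it only remains to establish the following result.

\begin{thm}[see \S\ref{FinalSect}]\label{Sublinear}
If $\Gamma$ is as in Theorem~\ref{Main}, then every coarsely convex length function on $\Gamma$ is sublinear.
\end{thm}

\begin{rem} \
\begin{enumerate}
\item The absolute value of a homogeneous quasimorphism is at bounded distance from a coarsely convex length function. Hence Theorem~\ref{Sublinear} also recovers the theorem of M.~Burger and N.~Monod \cite{BM} that such quasimorphisms vanish on $\Gamma$.
\item Averaging over the centralizer of a singular element, and comparing worst-case growth with growth for Haar measure, are ideas from the work of A.~Brown, D.~Fisher, and S.~Hurtado \cite{BFH}. We use exponential mixing where they use Ratner's theorems. The principle that a spectral gap implies concentration goes back to M.~Gromov and V.~Milman \cite{GM}. Detours inside a flat, like the one in \S\ref{FinalSect}, are familiar from \cite{LMR} and \cite{Lafforgue}.
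\end{enumerate}
\end{rem}

The paper is organized as follows:
\begin{enumerate}
\item[\S\ref{Intro}.] Introduction
\item[\S\ref{SL3Sect}.] The case of $\SL(3,\R)$
\item[\S\ref{ConvexSect}.] Preliminaries on convex sets
\item[\S\ref{LatticeSect}.] Preliminaries on lattices
\item[\S\ref{LengthSect}.] Length functions along singular geodesics
\item[\S\ref{HigherSect}.] Simple factors of higher rank
\item[\S\ref{RankOneSect}.] Simple factors of rank one
\item[\S\ref{FinalSect}.] Proof of Theorem~\ref{Sublinear}
\end{enumerate}

\section{The case of $\SL(3,\R)$}\label{SL3Sect}

The basic mechanism is easy to see in $\SL(3,\R)$. This section is only motivation, and is not used later.

Choose $h\in\Gamma$ and a vector $e$, such that $e$, $he$, $h^{-1}e$ is a basis of $\R^3$. In this basis, the top left entries of $h$ and $h^{-1}$ are both $0$. Let $a=\operatorname{diag}(t^2,t^{-1},t^{-1})$, where $t$ is large, and measure the size of a matrix by the logarithm of its condition number. Then $a^2$ has size $6\log t$, whereas $ah^{-1}a$ and $aha$ have size at most $3\log t+O(1)$. However,
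$$ah^{-1}a,\quad a^2,\quad aha$$
is a progression. So its middle term is much larger than both ends.

A long, random geodesic in the direction of $a$ passes close to this configuration somewhere. Therefore, convexity bounds the $\ell$-length of the geodesic by the $\ell$-lengths of two others that are shorter by a large constant. This is useful only if random fluctuations are smaller than the constant. They are, because $a$ commutes with a copy of $\SL(2,\R)$, which has a spectral gap on $\Gamma\backslash G$.

\section{Preliminaries on convex sets}\label{ConvexSect}

Left translations, right translations, and inversion take progressions to progressions, so they preserve convexity. By applying first a right translation and then a left translation, we see that
\begin{equation}\label{HullProduct}
\hull(F_1)\hull(F_2)\subseteq\hull(F_1F_2).
\end{equation}

\begin{proof}[\bf Proof of Lemma~\ref{SublinearToHull}]
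Let $S$ be a finite, symmetric generating set that contains $1$, and define
$$\ell(g)=\min\{\,n \ge 0\mid g\in\hull(S^n)\,\}.$$
This is a length function, by \eqref{HullProduct}, and it is coarsely convex with $D=0$. So it is sublinear. Hence $S^{n+1}\subseteq\hull(S^n)$ for some $n$. Then
$$\hull(S^n)\,S\subseteq\hull(S^{n+1})=\hull(S^n),$$
which implies $\hull(S^n)=\Gamma$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{NotDiffuse}, assuming Theorem~\ref{Main}]
The inverse image of a convex set under a homomorphism is convex. So any nontrivial quotient of $\Gamma$ is the hull of a (nonempty) finite set $F$. Fix $h\ne1$ in this quotient. Each element of $Fh^{-1}\cup Fh$ is reached from $F$ by adjoining finitely many middle terms. Let $A$ consist of $F$ and all of the elements that are adjoined along the way.

No point of $A\smallsetminus F$ is extreme, by construction. No point $f$ of $F$ is extreme, because $fh^{\pm1}\in A$. So the quotient is not diffuse. It also has no locally invariant order, because a maximal element of $A$ would be extreme.
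\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{NoLine}, assuming Theorem~\ref{Main}]
Write $\Gamma=\hull(F)$, and let $x\in\R$. The point $gx$ always lies between $gh^{-1}x$ and $ghx$. Therefore $\{\,g\mid gx\le\max Fx\,\}$ is convex, so it is all of $\Gamma$. Thus the orbit of $x$ has a largest element. That element is fixed by $\Gamma$, so it is equal to $x$.
\end{proof}

\section{Preliminaries on lattices}\label{LatticeSect}

If we divide $G$ by its center and its compact factors, then $\Gamma$ is divided by a finite normal subgroup. A length function descends to the quotient, by taking the minimum on each coset, and this changes it by only a bounded amount. So the following assumption is harmless.

\begin{assump}
From now on, $G$ and $\Gamma$ are as in Theorem~\ref{Main}, the center of $G$ is trivial, and $G$ has no compact factors.
\end{assump}

\begin{notation} \
\begin{itemize}
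\item $G=K\exp(\La^+)K$ is a Cartan decomposition, where $\La^+$ is a closed Weyl chamber in the Cartan subspace $\La$. The Cartan projection is $\kappa\colon G\to\La^+$, and the Weyl group is $W$.
\item $\omega_1,\dots,\omega_r \in \La^+$ is the basis of $\La$ dual to the simple roots. Each $\omega_i$ belongs to a single simple factor, and $r\ge2$.
\item $\dist$ is a left-invariant Riemannian metric on $G$, and $|g|=\dist(1,g)$. Up to multiplicative and additive constants, $|g|$ agrees with $\|\kappa(g)\|$ and with $\log\|\Ad g\|$.
\item $X=\Gamma\backslash G$, and $m$ is its $G$-invariant probability measure.
\end{itemize}
\end{notation}

We need two known theorems. The first is elementary when $\Gamma$ is cocompact.

\begin{thm}[Lubotzky--Mozes--Raghunathan \cite{LMR}]\label{LMRThm}
There is a constant $C$, such that $C^{-1}|\gamma|\le\|\gamma\|\le C|\gamma|$ for all $\gamma\in\Gamma$.
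\end{thm}

\begin{thm}[see {\cite[\S3]{KM} and \cite[\S1]{KS}}]\label{Mixing}
The representation of $G$ on the space $L^2_0(X)$ of functions of mean zero has a strong spectral gap. Consequently, there exist $C,\delta>0$ and an $L^2$-Sobolev norm $\Sob$, such that
$$\Bigl|\int\varphi(x)f(xg)\,dm-\int\varphi\,dm\int f\,dm\Bigr|\le Ce^{-\delta|g|}\,\Sob(\varphi)\,\Sob(f)$$
for all $g\in G$ and all smooth $\varphi,f$ with finite Sobolev norm.
\end{thm}

In particular, the action of $G$ on $X$ is mixing, so each flow $e^{t\omega_i}$ is ergodic.

\begin{cor}\label{Poincare}
If $L$ is a closed, nonamenable subgroup of $G$, then there exist a compact set $\Omega\subset L$ and a constant $C$, such that
$$\Bigl\|f-\int f\,dm\Bigr\|_2\le C\sup_{u\in\Omega}\|f(\,\cdot\,u)-f\|_2\qquad\text{for all $f\in L^2(X)$.}$$
\end{cor}

\begin{proof}
The exponential decay in Theorem~\ref{Mixing} implies that a tensor power of $L^2_0(X)$ is weakly contained in the regular representation of $G$ \cite{CHH}. Since $L$ is not amenable, that tensor power has no almost $L$-invariant vectors. So $L^2_0(X)$ has none.
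\end{proof}

\begin{notation}\label{ParabolicNotn}
Suppose $\omega=\omega_i$ has been chosen.
\begin{itemize}
\item $L$ is the centralizer of $\omega$. It is not amenable, because $r\ge2$.
\item $Q^\pm=LN^\pm$ are the associated opposite parabolic subgroups. As $t\to+\infty$, we have $e^{t\omega}ne^{-t\omega}\to1$ for $n\in N^-$, and $e^{-t\omega}ne^{t\omega}\to1$ for $n\in N^+$.
\item $\cell=N^-LN^+$ is the big cell, which is open and dense in $G$. For $j\in\cell$, we write
$$j=n^-(j)\,\pi(j)\,n^+(j),\qquad n^\pm(j)\in N^\pm,\quad \pi(j)\in L.$$
\item Flags $\xi\in G/Q^-$ and $\eta\in G/Q^+$ are \emph{opposite} if $(\xi,\eta)=(gQ^-,gQ^+)$ for some $g \in G$.
\item If $g^{-1}\gamma g\in\cell$, then we let $g^\gamma=g\,n^-(g^{-1}\gamma g)$.
\end{itemize}
\end{notation}

\begin{rem}\label{CellFacts} \
\begin{enumerate}
\item\label{CellFacts-Bruhat} By the Bruhat decomposition, $G$ is the union of the sets $Q^-wQ^+$, and also of the sets $Q^+wQ^+$, for $w\in W$. The flags $w'Q^-$ and $wQ^+$ are opposite if and only if $w'\omega=w\omega$.
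\item\label{CellFacts-dense} We have $g^{-1}\gamma g\in\cell$ if and only if $gQ^-$ is opposite to $\gamma gQ^+$. For each $\gamma$, this holds on an open, conull set of $g \in G$, because almost every $\xi$ is opposite to any two given flags.
\item\label{CellFacts-diffeo} The map $g\mapsto g^\gamma$ is a diffeomorphism between open subsets of $G$. Indeed, if $g^{-1}\gamma g=n^-\pi n^+$, then
$$(g^\gamma)^{-1}\gamma^{-1}g^\gamma=(n^-)^{-1}(n^+)^{-1}\pi^{-1},$$
so $g\mapsto g^{\gamma^{-1}}$ is its inverse.
\end{enumerate}
\end{rem}

\section{Length functions along singular geodesics}\label{LengthSect}

\begin{assump}
For the rest of the paper, $\ell$ is a coarsely convex length function on $\Gamma$, with constant $D$. By Theorem~\ref{LMRThm}, we may rescale it so that $\ell(\gamma)\le|\gamma|$ for all $\gamma$.
\end{assump}

\begin{notation} \
\begin{itemize}
\item For $p,q\in G$, let $d(p,q)$ be the smaller of $\dist(p,q)$ and
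$$\inf_{\gamma,\gamma'\in\Gamma}\bigl(\dist(p,\gamma)+\ell(\gamma^{-1}\gamma')+\dist(\gamma',q)\bigr).$$
Since $\ell(\gamma)\le|\gamma|$, this is a $\Gamma$-invariant pseudometric, with $d\le\dist$ and $d(\gamma,\gamma')=\ell(\gamma^{-1}\gamma')$.
\item For $x=\Gamma p\in X$ and $g\in G$, let $\Delta(x,g)=d(p,pg)$. Then
$$\Delta(x,g)\le|g| \quad\text{and}\quad \Delta(x,gg')\le\Delta(x,g)+\Delta(xg,g').$$
\item Let $M(g)=\int\Delta(x,g)\,dm(x)$ and $M_i(t)=M(e^{t\omega_i})$. These functions are subadditive, so the limit
$$\lambda_i=\lim_{t\to+\infty}M_i(t)/t$$
exists.
\item If $\kappa(g)=\sum_i t_i\omega_i$, let $M^*(g)=\sum_iM_i(t_i)$. Note that
\begin{equation}\label{MvsMstar}
M(g)\le M^*(g)+2\diam K .
\end{equation}
\end{itemize}
\end{notation}

Our first goal is to show that every $\lambda_i$ is $0$. The point of the next lemma is that $C_0$ does not depend on $t$ or $g$.

\begin{lem}\label{Concentration}
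There is a constant $C_0$ with the following property. For all $i$, all $t\ge0$, and all $g\in G$, each of these inequalities holds outside a set of $x \in X$ that has measure at most $1/100$:
\begin{enumerate}
\item\label{Conc-sing} $|\Delta(x,e^{t\omega_i})-M_i(t)|\le C_0$,
\item\label{Conc-gen} $\Delta(x,g)\le M^*(g)+C_0$,
\item\label{Conc-cpct} $\dist(p,\Gamma)\le C_0$, where $x=\Gamma p$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a=e^{t\omega_i}$. If $u$ centralizes $\omega_i$, then $pua=pau$, so
$$|\Delta(xu,a)-\Delta(x,a)|\le2|u| .$$
Hence Corollary~\ref{Poincare} bounds the variance of $\Delta(\,\cdot\,,a)$, independently of $t$. Chebyshev's inequality yields \eqref{Conc-sing}, with $1/100$ replaced by any given positive number.

For \eqref{Conc-gen}, write $g=k\,e^{t_1\omega_1}\cdots e^{t_r\omega_r}k'$ with $k,k'\in K$, and apply this to each of the $r$ middle factors, using the invariance of $m$. Finally, \eqref{Conc-cpct} holds because $m$ is finite.
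\end{proof}

\begin{defn}
A subset $\Lambda$ of $\Gamma$ \emph{surrounds the identity} if it has one of the forms
$$\{h,\ h^{-1}\}\qquad\text{or}\qquad\{u_+h,\ u_+^{-1}h,\ u_-h^{-1},\ u_-^{-1}h^{-1}\},$$
with $h,u_+,u_-\in\Gamma$. In that case, one or two applications of coarse convexity show that
\begin{equation}\label{Surround}
\ell(\gamma_1\gamma_2)\le\max_{\gamma\in\Lambda}\ell(\gamma_1\gamma\gamma_2)+2D\qquad\text{for all $\gamma_1,\gamma_2\in\Gamma$.}
\end{equation}
\end{defn}

\begin{prop}\label{Key}
Let $C_1=7C_0+2D+3$, and suppose
\begin{itemize}
\item $\omega=\omega_i$,
\item $\Lambda$ surrounds the identity,
\item $g_0\in G$, and $g_0^{-1}\gamma g_0\in\cell$ for each $\gamma\in\Lambda$, and
\item $\tau_\gamma>0$ for each $\gamma\in\Lambda$.
\end{itemize}
Then there exists $\gamma\in\Lambda$, such that
$$\tau_\gamma\lambda_i\le M^*\bigl(e^{\tau_\gamma\omega}\,\pi(g_0^{-1}\gamma g_0)\bigr)+C_1.$$
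\end{prop}

\begin{proof}
Let $\pi_\gamma=\pi(g_0^{-1}\gamma g_0)$ and $R_\gamma=M^*(e^{\tau_\gamma\omega}\pi_\gamma)$. Fix a small ball around $g_0$, on whose closure $g^{-1}\gamma g\in\cell$ and $\dist\bigl(\pi(g^{-1}\gamma g),\pi_\gamma\bigr)\le1$, for all $\gamma \in \Lambda$. Let $T$ be large. Choose $g$ at random in the ball, and $t$ at random in $[T/3,2T/3]$, uniformly and independently. Put
$$p=ge^{-t\omega},\qquad q=pe^{T\omega},\qquad p_\gamma=g^\gamma e^{-t\omega}.$$

\step{1}{If $T$ is large enough, then
$$d(p,\gamma q)\le\Delta(\Gamma p_\gamma,e^{T\omega}\pi_\gamma)+3 \quad\text{for all $\gamma \in \Lambda$.}$$}
Write $g^{-1}\gamma g=n^-\pi n^+$, where the three factors stay in a compact set. Then
$$p_\gamma=p\cdot e^{t\omega}n^-e^{-t\omega}
\quad\text{and}\quad
\gamma q=p_\gamma e^{T\omega}\pi\cdot e^{-(T-t)\omega}n^+e^{(T-t)\omega}.$$
The conjugates of $n^-$ and $n^+$ in these formulas tend to $1$ as $T\to\infty$. The claim follows, since $\dist(\pi,\pi_\gamma)\le1$.

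\step{2}{As $T\to\infty$, the laws of $\Gamma p$ and $\Gamma p_\gamma$ converge to $m$ in total variation.}
The law of $\Gamma g$ is absolutely continuous. So is the law of $\Gamma g^\gamma$, by Remark~\ref{CellFacts}\eqref{CellFacts-diffeo}. Now apply the mean ergodic theorem in $L^1(X)$ to their densities.

\step{3}{For all large $T$, we have
$$M_i(T)\le\max_{\gamma\in\Lambda}\bigl(M_i(T-\tau_\gamma)+R_\gamma\bigr)+C_1.$$}
Consider the following conditions, of which there are at most eleven:
\begin{gather*}
d(p,q)\ge M_i(T)-C_0,\qquad\dist(p,\Gamma)\le C_0,\qquad\dist(q,\Gamma)\le C_0,\\
\Delta(\Gamma p_\gamma,e^{(T-\tau_\gamma)\omega})\le M_i(T-\tau_\gamma)+C_0\qquad(\gamma\in\Lambda),\\
\Delta(\Gamma p_\gamma e^{(T-\tau_\gamma)\omega},e^{\tau_\gamma\omega}\pi_\gamma)\le R_\gamma+C_0\qquad(\gamma\in\Lambda).
\end{gather*}
By Lemma~\ref{Concentration} and Step~2, each fails with probability at most $1/100+o(1)$. So they all hold for some choice of $g$ and $t$.

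Let $\gamma_1$ and $\gamma_2$ be elements of $\Gamma$ within $C_0$ of $p$ and $q$, respectively. Then $\gamma\gamma_2$ is within $C_0$ of $\gamma q$. Applying \eqref{Surround} to $\gamma_1^{-1}$ and $\gamma_2$ gives
$$M_i(T)-C_0\le d(p,q)\le\max_{\gamma\in\Lambda}d(p,\gamma q)+4C_0+2D.$$
On the other hand, Step~1 and the last two conditions imply
$$d(p,\gamma q)\le M_i(T-\tau_\gamma)+R_\gamma+2C_0+3.$$

\step{4}{Completion of the proof.}
Suppose $R_\gamma+C_1<\tau_\gamma\lambda_i$ for every $\gamma \in \Lambda$. Choose $\lambda'<\lambda_i$, such that $R_\gamma+C_1\le\tau_\gamma\lambda'$ for every $\gamma \in \Lambda$. By Step~3, the function $E(T)=M_i(T)-\lambda'T$ satisfies
$$E(T)\le\max_{\gamma\in\Lambda}E(T-\tau_\gamma)$$
for all large $T$. So $E$ is bounded above. This is impossible, because $E(T)/T\to\lambda_i-\lambda'>0$.
\end{proof}

\section{Simple factors of higher rank}\label{HigherSect}

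\begin{prop}\label{HigherRank}
If $\omega_i$ belongs to a simple factor $G_1$ with $\Rrank G_1\ge2$, then $\lambda_i=0$.
\end{prop}

We use some standard facts about semialgebraic sets \cite{BCR}, regarding $G$ as a group of matrices via $\Ad$. The following lemma generalizes the choice of basis in \S\ref{SL3Sect}.

\begin{lem}\label{Triple}
If $\omega=\omega_i$ belongs to a simple factor of real rank at least two, then there exist $h\in\Gamma$ and $g_*\in G$, such that neither $g_*^{-1}hg_*$ nor $g_*^{-1}h^{-1}g_*$ lies in $\cell$.
\end{lem}

\begin{proof}
Let $Y=G/Q^+$. Say that $(\eta_1,\eta,\eta_2)\in Y^3$ is \emph{good} if some $\xi \in G/Q^-$ is opposite to $\eta$, but is opposite to neither $\eta_1$ nor $\eta_2$. By Remark~\ref{CellFacts}\eqref{CellFacts-dense}, it suffices to find a good triple of the form $(h^{-1}\eta,\eta,h\eta)$, with $h\in\Gamma$.

Any pair $(\eta_1,\eta_2)$ can be written as $(gQ^+,gwQ^+)$, with $g \in G$ and $w\in W$. The orbit $W\omega$ spans a space of dimension at least two, and its sum is $0$, so it has at least three elements. Choose $w' \in W$ with $w'\omega\notin\{\omega,w\omega\}$. Then $\xi=gw'Q^-$ is opposite to neither $\eta_1$ nor $\eta_2$, and it is opposite to almost every $\eta$. By Fubini's theorem, almost every triple is good.

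The group $G$ has an open, dense orbit on $Y\times Y$. If $(\eta_1,\eta)$ and $(\eta,\eta_2)$ both lie in this orbit, then some $h\in G$ takes the first pair to the second. Hence the analytic map
$$G\times Y\to Y^3,\qquad(h,\eta)\mapsto(h^{-1}\eta,\eta,h\eta)$$
has an image with nonempty interior. Its domain is connected, so it is a submersion almost everywhere. Therefore, almost every $h \in G$ occurs in a good triple. The exceptional elements $h$ form a semialgebraic set of measure zero, which is not Zariski dense. By the Borel Density Theorem, this set does not contain $\Gamma$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{HigherRank}]
Let $\rho$ be the sum of the positive roots, counted with multiplicity, and let $\nu(g)=\rho\bigl(\kappa(g)\bigr)$. Then $\nu(g)$ is the logarithm of the norm of an exterior power of $\Ad g$, so $\nu$ is subadditive. Also, $\nu(e^v)=\max_{w\in W}\rho(wv)$ for $v\in\La$. Since $\rho$ is regular, the maximum is attained only when $wv\in\La^+$.

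Let $c$ be the largest of the ratios $\lambda_k/\rho(\omega_k)$, for $\omega_k$ belonging to $G_1$. It suffices to show $c=0$, so we may assume that $\omega=\omega_i$ attains the maximum. If $g\to\infty$, and the components of $g$ outside $G_1$ remain bounded, then
\begin{equation}\label{MstarBound}
M^*(g)\le c\,\nu(g)+o(|g|).
\end{equation}
Let $h$ and $g_*$ be as in Lemma~\ref{Triple}. Write $j_\pm(g)=g^{-1}h^{\pm1}g$, and let $s\to\infty$.

\step{1}{There is $\varepsilon>0$, such that
$$\nu\bigl(e^{s\omega}j_\pm(g_*)e^{s\omega}\bigr)\le\bigl(2\rho(\omega)-\varepsilon\bigr)s+O(1).$$}
For either sign, we have $j_\pm(g_*)=q^-wq^+$, with $q^- \in Q^-$, $q^+\in Q^+$, and $w\omega\ne\omega$. The elements $e^{s\omega}q^-e^{-s\omega}$ and $e^{-s\omega}q^+e^{s\omega}$ remain bounded. So the left side is $s\,\nu(e^{\omega+w\omega})+O(1)$. No element of $W$ takes both $\omega$ and $w\omega$ into $\La^+$, so $\nu(e^{\omega+w\omega})<2\rho(\omega)$.

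\step{2}{There are elements $g_s\to g_*$, such that
\begin{itemize}
\item the estimate of Step~1 holds with $g_s$ in place of $g_*$, and
\item $j_\pm(g_s)\in\cell$, and its three factors are at distance $O(s)$ from~$1$.
\end{itemize}}
The set of $g$ with $j_+(g),j_-(g)\in\cell$ is dense and semialgebraic. By the curve selection lemma, it contains a semialgebraic curve $g(x)$, defined for small $x>0$, that tends to $g_*$ as $x\to0$. After reparametrizing by a power of $x$, we have $\dist\bigl(g(x),g_*\bigr)\le x$. The matrix entries of the three factors of $j_\pm\bigl(g(x)\bigr)$ are semialgebraic functions of $x$, so they grow at most polynomially in $1/x$.

Let $g_s=g(e^{-Bs})$, where $B$ is a constant. This gives the second assertion. If $B$ is large enough, then $e^{s\omega}j_\pm(g_s)e^{s\omega}$ is at bounded distance from $e^{s\omega}j_\pm(g_*)e^{s\omega}$, which gives the first.

\step{3}{We have $c=0$.}
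For either sign, write $j=j_\pm(g_s)=n^-\pi n^+$. Let $\tau=B's$, where $B'\ge2$ is a constant so large that $e^{\tau\omega/2}n^-e^{-\tau\omega/2}$ and $e^{-\tau\omega/2}n^+e^{\tau\omega/2}$ remain bounded. Then
\begin{align*}
\nu(e^{\tau\omega}\pi)&=\nu(e^{\tau\omega/2}je^{\tau\omega/2})+O(1)\\
&\le(\tau-2s)\rho(\omega)+\nu(e^{s\omega}je^{s\omega})+O(1)\\
&\le\tau\rho(\omega)-\varepsilon s+O(1).
\end{align*}
We have $|e^{\tau\omega}\pi|=O(s)$. Since $N^\pm\subset G_1$, the components of $\pi$ outside $G_1$ are those of $j$, so they are bounded. Hence \eqref{MstarBound} yields
$$M^*(e^{\tau\omega}\pi)\le\tau\lambda_i-c\varepsilon s+o(s),$$
for both signs. Proposition~\ref{Key}, with $\Lambda=\{h,h^{-1}\}$ and $g_0=g_s$, now tells us that $c\varepsilon s\le o(s)+C_1$. So $c=0$.
\end{proof}

\section{Simple factors of rank one}\label{RankOneSect}

\begin{prop}\label{RankOne}
If $\omega_i$ belongs to a simple factor $G_1$ with $\Rrank G_1=1$, then $\lambda_i=0$.
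\end{prop}

Here a single progression is not enough. It can shorten a geodesic in $G_1$, but only at a large cost in the other factors. A second progression will remove that cost.

\begin{notation}
Let $\omega=\omega_i$. Write $G=G_1\times G'$, and $\gamma=(\gamma_1,\gamma')$ for $\gamma \in G$. Note that $G'$ is noncompact, and $L=K_1e^{\R\omega}\times G'$ for a compact group $K_1$.

For $j\in G_1\cap\cell$, define $\sigma(j) \in \R$ by $\pi(j)\in K_1e^{\sigma(j)\omega}$. For all other $j\in G_1$, let $\sigma(j)=-\infty$. For $f\in G_1$ and $\gamma\in\Gamma$, let
$$\sigma_f(\gamma)=\sigma(f^{-1}\gamma_1f).$$
\end{notation}

\begin{rem}\label{SigmaFacts} \
\begin{enumerate}
\item The function $\sigma\colon G_1\to[-\infty,\infty)$ is continuous. Indeed, it is a positive multiple of the logarithm of the absolute value of the determinant of the map $\mathfrak n^+\to\mathfrak g/\mathfrak q^-\cong\mathfrak n^+$ induced by $\Ad j$.
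\item\label{Sigma-flags} The spaces $G/Q^\pm$ are both identified with the boundary of the symmetric space of $G_1$, and two flags are opposite if and only if they are distinct. Thus $\sigma_f(\gamma)=-\infty$ if and only if $\gamma_1$ takes $fQ^+$ to $fQ^-$.
\item\label{Sigma-cocycle} We have $\sigma_{fe^{t\omega}}=\sigma_f$. Also, if $\sigma_f(\gamma)$ is finite, then
$$\sigma_f(u\gamma)=\sigma_{f^\gamma}(u)+\sigma_f(\gamma) \quad\text{for all $u \in \Gamma$.}$$
To see this, write $f^{-1}\gamma_1f=n^-\pi n^+$, and note that
$$f^{-1}u_1\gamma_1f=n^-\cdot(f^\gamma)^{-1}u_1f^\gamma\cdot\pi n^+ .$$
\end{enumerate}
\end{rem}

\begin{proof}[\bf Proof of Proposition~\ref{RankOne}] \

\step{1}{It suffices to find, for each $B>0$, an element $f \in G_1$ and a set $\Lambda$ surrounding the identity, such that
\begin{equation}\label{Goal}
\sigma_f(\gamma)<-B\,(|\gamma'|+1)\qquad\text{for all $\gamma\in\Lambda$.}
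\end{equation}}
After perturbing $f$, we may assume that each $\sigma_f(\gamma)$ is finite. Apply Proposition~\ref{Key} with $g_0=f$ and $\tau_\gamma=-\sigma_f(\gamma)$. We have
$$e^{\tau_\gamma\omega}\pi(f^{-1}\gamma f)\in K_1\times\{\gamma'\},$$
and $M^*(g)=O(|g|+1)$ for all $g$. So $B\lambda_i$ is bounded, independently of $B$. Therefore $\lambda_i=0$.

\step{2}{There exist $u\in\Gamma$, $f_+,f_-\in G_1$, and $C_2 > 0$, such that the conjugacy class of $u'$ in $G'$ is unbounded, and
$$\sigma_{f_\epsilon}(u^\epsilon)=-\infty,\qquad\sigma_{f_\epsilon}(u^{-\epsilon})<C_2\qquad\text{for $\epsilon=\pm1$.}$$}
By the Borel Density Theorem, we may choose $u$ so that $u_1\ne1$, and $u'$ is not in a given minimal parabolic subgroup of $G'$. Then the conjugates of $u'$ by a suitable one-parameter subgroup are unbounded. Let $\eta$ be a boundary point that is not fixed by $u_1$, and choose $f_\epsilon$ with $f_\epsilon Q^+=\eta$ and $f_\epsilon Q^-=u_1^\epsilon\eta$. Now use Remark~\ref{SigmaFacts}\eqref{Sigma-flags}, and let $C_2$ be large.

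\medskip
Given $B$, let $s=4B+C_2$.

\step{3}{There exist $h\in\Gamma$ and $y_+,y_-\in G'$, such that, for $\epsilon=\pm1$:
\begin{itemize}
\item $\sigma_f(h^\epsilon)<-s$ for all $f$ near $1$, and
\item $(h')^\epsilon=y_\epsilon(u')^\epsilon y_\epsilon^{-1}\,b_\epsilon$, with $|b_\epsilon|\le2$.
\end{itemize}}
Let $w\in G_1$ represent the nontrivial element of its Weyl group, so $\sigma(w^{\pm1})=-\infty$. Choose a neighborhood $V$ of $1$ in the unit ball of $G$, such that $\sigma(j_1^{\pm1})<-s$ for all $j\in V(\{w\}\times G')V$. If $z$ is a sufficiently large conjugate of $u'$, then mixing provides an element $h\in\Gamma\cap V(w,z)V$. The first assertion follows by continuity.

For the second, write $h'=b_1zb_2$ with $|b_1|,|b_2|\le1$. (We may assume that the metric on $G$ is a product.) Then
$$h'=(b_1zb_1^{-1})(b_1b_2)\quad\text{and}\quad(h')^{-1}=(b_2^{-1}z^{-1}b_2)(b_1b_2)^{-1}.$$

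\step{4}{We may choose $f$ as in Step~3, so that, for $\epsilon=\pm1$, the number $\sigma_f(h^\epsilon)$ is finite, and the $e^{\R\omega}$-orbit of $\Gamma(f^{h^\epsilon},y_\epsilon)$ is dense in $X$.}
By ergodicity, almost every point of $X$ has a dense orbit. The set of such points is invariant under $G'$, because $G'$ centralizes $\omega$. So its inverse image in $G$ is the product of $G'$ with a conull subset of $G_1$. By Remark~\ref{CellFacts}\eqref{CellFacts-dense} and \eqref{CellFacts-diffeo}, almost every $f$ has the desired properties.

\step{5}{Construction of $\Lambda$.}
Fix $\epsilon$, and write $\gamma=h^\epsilon$. By Step~4, there exist $\theta\in\Gamma$ and $t\in\R$, such that $\theta^{-1}(f^\gamma e^{t\omega},y_\epsilon)$ is as close as we like to $(f_\epsilon,1)$. Let $u_\epsilon=\theta u^\epsilon\theta^{-1}$.

In the second coordinate, $u_\epsilon'$ is close to $y_\epsilon(u')^\epsilon y_\epsilon^{-1}$. So we may assume
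$$|(u_\epsilon^{-1}\gamma)'|\le3\qquad\text{and}\qquad|(u_\epsilon\gamma)'|\le2|h'|+3.$$
In the first coordinate, Remark~\ref{SigmaFacts}\eqref{Sigma-cocycle} gives
$$\sigma_f(u_\epsilon^{\pm1}\gamma)=\sigma_{\theta_1^{-1}f^\gamma e^{t\omega}}(u^{\pm\epsilon})+\sigma_f(\gamma).$$
The subscript on the right is close to $f_\epsilon$. By Step~2 and continuity, we may therefore assume
$$\sigma_f(u_\epsilon^{-1}\gamma)<C_2-s=-4B\qquad\text{and}\qquad\sigma_f(u_\epsilon\gamma)<-B\,(2|h'|+4).$$
Thus \eqref{Goal} holds for $\Lambda=\{u_+^{\pm1}h,\ u_-^{\pm1}h^{-1}\}$.
\end{proof}

\section{Proof of Theorem~\ref{Sublinear}}\label{FinalSect}

Propositions~\ref{HigherRank} and~\ref{RankOne} tell us that every $\lambda_i$ is $0$. Together with \eqref{MvsMstar}, this implies
\begin{equation}\label{MeanSublinear}
M(g)=o(|g|)\qquad\text{as $g\to\infty$.}
\end{equation}
We must pass from this statement about averages to a bound on $\ell(\gamma)$ for every $\gamma$. The geodesic from $1$ to $\gamma$ may be far from typical, so we go around it.

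\begin{notation} \
\begin{itemize}
\item Write $\gamma=kak'$, with $k,k'\in K$, $a=e^v$, and $v\in\La^+$. We let $\gamma \to \infty$, so we may assume $\|v\|\ge1$.
\item Let $P$ be the minimal parabolic subgroup corresponding to $\La^+$, and let $U$ be the unipotent radical of the opposite one. For $b\in\exp\La^+$, the elements $b^{-1}pb$ and $bnb^{-1}$ are uniformly bounded, when $p$ and $n$ range over compact subsets of $P$ and $U$.
\item Let $p,p'\in P$ and $n\in U$ be independent random elements, with fixed smooth, compactly supported densities. Then $pn$ and $np'$ have bounded, compactly supported densities on $G$.
\item Let $g=kp\,(ana^{-1})$.
\item Fix a unit vector $H\in\La^+$. Let $t=B\|v\|$ and $b=e^{tH}$, where the constant $B\ge1$ will be chosen in Step~3.
\end{itemize}
Expectation is denoted by $\mathbb E$, and the letter $C$ denotes constants that do not depend on $\gamma$ or $B$.
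\end{notation}

The point $g$ is at bounded distance from $1$. The point
$$ga=\gamma\,(k')^{-1}(a^{-1}pa)\,n$$
is at bounded distance from $\gamma$. Therefore
\begin{equation}\label{ThreeLegs}
\ell(\gamma)\le C+\mathbb E\,d(g,gb^{-1})+\mathbb E\,d(gb^{-1},gab)+\mathbb E\,d(ga,gab).
\end{equation}

\step{1}{We have $\mathbb E\,d(g,gb^{-1})=o(t)$.}
Both $gb^{-1}$ and $kpnb^{-1}$ are at bounded distance from $kpb^{-1}$. So
$$d(g,gb^{-1})\le\Delta(\Gamma kpn,b^{-1})+C .$$
The law of $\Gamma kpn$ has density at most $C$. Hence the expectation is at most $C\,M(b^{-1})+C$, and \eqref{MeanSublinear} applies.

\step{2}{We have $\mathbb E\,d(ga,gab)=o(t)$.}
The point $gap'b$ is at bounded distance from $gab$. So
$$d(ga,gab)\le\Delta(\Gamma gap',b)+C .$$
We have $\Gamma gap'=\Gamma(k')^{-1}(a^{-1}pa)\cdot np'$, where $(k')^{-1}(a^{-1}pa)$ is bounded and is independent of $np'$. So the law of this point has density at most $C$, and we conclude as in Step~1.

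\step{3}{For a suitable constant $B$, we have $\mathbb E\,d(gb^{-1},gab)=o(t)$.}
Let $\varphi$ be the density of the law of $\Gamma g$. The law of $ana^{-1}$ is obtained from that of $n$ by the automorphism $\Ad a$, and $g$ stays in a fixed compact set. So $\varphi$ is smooth, and $\Sob(\varphi)\le e^{C\|v\|}$. Choose $B$ so large that, with $\delta$ as in Theorem~\ref{Mixing},
\begin{equation}\label{ChooseB}
\sup_{x \in \La,\ \|x\|\ge t}\ e^{-\delta|e^x|}\,\Sob(\varphi)\to0\qquad\text{as $\gamma\to\infty$.}
\end{equation}

Since $\dim\La\ge2$, we can join $-tH$ to $tH$ by a semicircle of radius $t$, and then continue in a straight line to $tH+v$. This path has length at most $5t$. It does not enter the open ball of radius $t$, because $\langle H,v\rangle\ge0$. Fix a large number $E$, and choose points
$$-tH=x_0,\ x_1,\ \dots,\ x_N=tH+v$$
on the path, with $\|x_{j+1}-x_j\|\le E$ and $N\le5t/E+1$. Let $f_j=\Delta(\,\cdot\,,e^{x_{j+1}-x_j})$. Then
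$$\mathbb E\,d(gb^{-1},gab)\le\sum_{j<N}\int\varphi(x)\,f_j(xe^{x_j})\,dm(x).$$

Each $f_j$ is bounded and Lipschitz, with constants that depend only on $E$. By convolving with a bump function, we can approximate it uniformly, to within $1$, by a smooth function whose Sobolev norm is bounded in terms of $E$. So Theorem~\ref{Mixing} and \eqref{ChooseB} imply that, when $\gamma$ is large, every term of the sum is at most
$$3+\max_{\|x\|\le E}M(e^x).$$
Hence
$$\limsup_{\gamma\to\infty}\frac{\mathbb E\,d(gb^{-1},gab)}{t}\le\frac5E\Bigl(3+\max_{\|x\|\le E}M(e^x)\Bigr).$$
By \eqref{MeanSublinear}, the right side tends to $0$ as $E\to\infty$.

\step{4}{Completion of the proof.}
From \eqref{ThreeLegs} and Steps 1, 2, and~3, we have $\ell(\gamma)=o(t)$. Since $t=B\|v\|=O(\|\gamma\|)$, the length function $\ell$ is sublinear. This proves Theorem~\ref{Sublinear}, and Theorem~\ref{Main} follows from Lemma~\ref{SublinearToHull}. \hfill\qedsymbol

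\end{document}
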